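\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ep}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\title{Directions and power residues in $\F_p^d$: the exponent $1/3$ in every dimension}
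\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\chi$ be a character of order $k\ge2$ modulo a prime $p$, and let $t=(p-1)/k$ be large. Let $f(x,y)$ be any polynomial of bounded degree in two blocks of variables that is not of the form $f_1(x)f_2(y)f_3(x,y)^k$. We prove that the matrix $\big(\chi(f(a,b))\big)_{a\in A,\,b\in B}$ has rank at least a fixed power of $t$, unless $A$ or $B$ lies on a hypersurface of degree at most $t^{1/3+\ep}$. Consequently, a subset of $\F_p^d$ whose directions obey a power residue condition lies on a hypersurface of degree at most $p^{1/3+\ep}$. The method is to bound the growth of a module of Taylor expansions on a high power of $B$, using Bernstein--Sato identities reduced modulo~$p$.
\end{abstract}

\section{Introduction}

\subsection{Sets whose directions obey a power residue condition}

Let $p$ be a prime. For $U\subset\F_p^d$, the set of \emph{directions determined} by $U$ is
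\[
\mathcal{D}_U=\big\{[u-u']\colon u,u'\in U,\ u\ne u'\big\}\subset\mathbb{P}^{d-1}(\F_p).
\]
R\'edei and Sz\H{o}nyi~\cite[Theorem 5.2]{Sz} showed that a noncollinear set $U\subset\F_p^2$ of at most $p$ points has $|\mathcal{D}_U|\ge(|U|+3)/2$. For Cartesian products, this bound can be doubled~\cite[Theorem 1]{DSW}.

\begin{theorem}[Di Benedetto/Solymosi/White]\label{dsw}
If $A,B\subset\F_p$ satisfy $|A|,|B|\ge2$ and $|A||B|<p$, then $|\mathcal{D}_{A\times B}|\ge|A||B|-\min\{|A|,|B|\}+2$.
\end{theorem}

The best known application is to cliques $A$ in the Paley graph. For such a set, every slope of $A\times A$ other than $0$ and $\infty$ is a square, and Theorem~\ref{dsw} recovers the bound $|A|\le\sqrt{p/2}+1$ of Hanson and Petridis~\cite{HP}. No count of directions can lower the exponent $\frac12$. Indeed, Martin, White, and Yip~\cite{MWY} found an asymptotic formula for the number of directions of $[n]\times[n]$, and it shows that this number has order $n^2$ throughout the range $n<\sqrt p$. To go further one must use the fact that the slopes are power residues. This was recently done by Cochrane~\cite[Proposition 1.3]{Co}.

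\begin{theorem}[Cochrane]\label{coch}
Let $H$ be a proper subgroup of $\F_p^*$, and let $A,B\subset\F_p$. If $A+B\subset H\cup\{0\}$, then $\min\{|A|,|B|\}<10|H|^{2/5}$.
\end{theorem}

The proof of Theorem~\ref{coch} rests on explicit identities for the binomial series. In this paper we show that the phenomenon belongs neither to the polynomial $x+y$, nor to one dimension, nor to Cartesian products. In general the right measure of a set is the following.

\begin{defn}
For a finite set $S\subset\overline{\F}_p^{\,n}$, let $\delta(S)$ be the least degree of a nonzero polynomial that vanishes on $S$.
\end{defn}

Thus $\delta(S)=|S|$ when $n=1$, and $\delta(S_1\times S_2)=\min\{\delta(S_1),\delta(S_2)\}$. We also have $\delta(S_1\cup S_2)\le\delta(S_1)+\delta(S_2)$, and $\delta(S)$ does not change when the field of coefficients is enlarged.

Throughout the paper, $\chi$ is a character of $\F_p^*$ of order $k\ge2$, extended by $\chi(0)=0$, and
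\[
t=\frac{p-1}{k}.
\]
If $Q$ is a form whose degree is divisible by $k$, then $\chi\circ Q$ is a function of directions.

\begin{theorem}\label{maind}
Let $\ep>0$. Let $Q\in\F_p[X_1,\dots,X_d]$ be a form whose degree is divisible by $k$ and which is not a constant multiple of a $k$th power. Suppose that $p$ is sufficiently large in terms of $d$, $\deg Q$, and $\ep$. If $U\subset\F_p^d$ and $\chi\circ Q$ takes at most one nonzero value on $\mathcal{D}_U$, then $U$ lies on a hypersurface of degree at most $p^{1/3+\ep}$.
\end{theorem}

\begin{example}\rm
Take $k=2$ and $Q=X_1X_2$. The points $(u,u^{-1})$ with $u$ a nonzero square form an admissible set of size $(p-1)/2$. So Theorem~\ref{maind} has to be a statement about degree rather than cardinality. On the other hand, $A\times A$ is admissible when $A$ is a clique in the Paley graph, and $\delta(A\times A)=|A|$. In this case the theorem replaces Cochrane's exponent $\frac25$ by $\frac13+\ep$.
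\end{example}

\subsection{The rank of the matrix $\chi(f(a,b))$}

Theorem~\ref{maind} follows from a result about arbitrary polynomials. Let $x=(x_1,\dots,x_d)$ and $y=(y_1,\dots,y_e)$.

\begin{defn}
A polynomial $f\in\F_p[x,y]$ is \emph{degenerate} if $f=f_1(x)f_2(y)f_3(x,y)^k$ for some polynomials $f_1,f_2,f_3$ over $\overline{\F}_p$.
\end{defn}

For degenerate $f$, the function $\chi(f(a,b))$ agrees, away from the zeros of $f$, with a matrix of rank one. Our main theorem says that for every other polynomial, such a matrix has large rank as soon as the two sets pass the cube-root threshold.

\begin{theorem}\label{maint}
Let $d,e,D$ be positive integers and let $0<\ep\le\frac12$. The following holds once $t$ is sufficiently large in terms of $d,e,D,\ep$. Let $f\in\F_p[x,y]$ be nondegenerate of degree at most $D$, let $t^\ep\le\alpha\le t^{1/2}$, and let $A\subset\F_p^d$ and $B\subset\F_p^e$ satisfy
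\[
\delta(A)\ge\alpha\qquad\text{and}\qquad\delta(B)\ge\frac{t^{1+\ep}}{\alpha^2}.
\]
Then every matrix $(c_{ab})_{a\in A,\,b\in B}$ over $\F_p$ with $c_{ab}=f(a,b)^t$ whenever $f(a,b)\ne0$ has rank at least $t^{\ep^2/(30(d+1))}$.
\end{theorem}

The theorem is uniform in $k$ and in the coefficients of $f$. Here is its balanced case.

\begin{cor}\label{balanced}
Let $0<\ep\le\frac16$, let $f$ be as in Theorem~\ref{maint}, and let $t$ be sufficiently large. Suppose that $\delta(A),\delta(B)\ge t^{1/3+\ep}$. Then $\chi(f(a,b))$ takes at least two nonzero values on $A\times B$, and the complex matrix $\big(\chi(f(a,b))\big)_{a\in A,\,b\in B}$ has rank at least $t^{3\ep^2/(10(d+1))}$.
\end{cor}

One may take for $f(x,y)$ a dot product $x\cdot y+1$, a squared distance, a determinant $\det(x-y)$ of matrices, a resultant, or the norm of $x-y$ from $\F_{p^d}$ to $\F_p$. With the last choice, for instance, we find that for fixed $d$ and large $p$ every clique in the Paley graph of order $p^d$ lies on a hypersurface of degree at most $p^{1/3+\ep}$ in $\F_p^d$. The rank bound is of interest even in one dimension, where Theorem~\ref{coch} concerns only submatrices that are constant.

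\begin{cor}\label{recurrence}
Let $0<\ep\le\frac16$, and let $P\in\F_p[X]$ not be a constant multiple of a $k$th power. Let $t$ be sufficiently large in terms of $\deg P$ and $\ep$, and let $t^{1/3+\ep}\le n\le p$. Then every $n\times n$ submatrix of $\big(\chi(P(a+b))\big)_{a,b\in\F_p}$ has rank at least $t^{\ep^2/7}$. In particular, no $2n$ consecutive terms of the sequence $\chi(P(j))$ satisfy a linear recurrence of order less than $t^{\ep^2/7}$.
\end{cor}

We should say plainly what is not proved here. We obtain no cancellation in the sum of $\chi(f(a,b))$ over $A\times B$. We do not bound the size of a set that lies on a hypersurface of low degree, and we do not improve Theorem~\ref{dsw} itself. We also expect that $\frac13$ can be replaced by $0$, as is conjectured for $f=x+y$ (see~\cite[Section 1]{HP}).

Several ingredients come from earlier work. Raising the exponent $t$ slightly, so that Taylor coefficients become polynomials, is the device of Hanson and Petridis~\cite{HP}. Cochrane~\cite{Co} had the ideas of passing from $B$ to $B^2$ and of finding the contradiction at a pole by means of a Wronskian, in the manner of Guruswami and Kopparty~\cite{GK}. The discriminant argument in Lemma~\ref{disc} is a variant of Lewko's estimate~\cite{Le} for the multiplicities of a squarefree polynomial along parallel lines. What we add is an argument that gains a fixed power of $t$ from each factor of $B^r$, for arbitrary $r$. It uses only dimension counts and Bernstein--Sato identities, and this is why it applies to every $f$.

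\section{Reduction to a growth estimate}\label{reduction}

In this section we deduce the results of the introduction from Theorem~\ref{maint}, and then reduce that theorem to Proposition~\ref{growth}.

\begin{proof}[Proof of Corollaries~\ref{balanced} and~\ref{recurrence} and of Theorem~\ref{maind}]
Apply Theorem~\ref{maint} with $\alpha=t^{1/3+\ep}$ and with $3\ep$ in place of $\ep$. There is a ring homomorphism $\mathbb{Z}[e^{2\pi i/k}]\to\F_p$ sending $\chi(u)$ to $u^t$ for every $u$, and it cannot increase the rank of a matrix. If $\chi\circ f$ took at most one nonzero value, then $(c_{ab})$ could be chosen to be constant. This proves Corollary~\ref{balanced}.

The polynomials $P(x+y)$ and $Q(x-y)$ are nondegenerate, since each has an irreducible factor that involves both $x$ and $y$ and whose multiplicity is not divisible by $k$. Theorem~\ref{maind} is the case $A=B=U$ of Corollary~\ref{balanced}; note that $k\le\deg Q$, so that $t$ is large. Corollary~\ref{recurrence} is the case $d=e=1$, since a recurrence of order $l$ forces the associated Hankel matrix to have rank at most $l$.
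\end{proof}

From now on $\F=\overline{\F}_p$. We need a form of Waldschmidt's inequality~\cite{Wa}. The short proof is the Frobenius argument familiar from~\cite{HH}.

\begin{lemma}\label{wald}
Let $S\subset\F^n$ be finite. If a nonzero polynomial $P$, with coefficients in any extension of $\F$, vanishes to order at least $\mu>0$ at each point of $S$, then $\deg P\ge\mu\,\delta(S)/n$.
\end{lemma}

\begin{proof}
Expanding the coefficients in a basis, we may assume that they lie in $\F$. Let $q$ be a power of $p$, put $j=\lceil nq/\mu\rceil$, and write $P^j=\sum_{\mathbf i}X^{\mathbf i}P_{\mathbf i}^q$ with $\mathbf i\in[0,q)^n$. For $a\in S$, the polynomial $P^j$ lies in the ideal generated by the $(X_l-a_l)^q$. Modulo this ideal, the $X^{\mathbf i}$ form a basis and $P_{\mathbf i}^q\equiv P_{\mathbf i}(a)^q$. Hence every $P_{\mathbf i}$ vanishes on $S$, and $q\,\delta(S)\le j\deg P$. Now let $q\to\infty$.
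\end{proof}

Fix $f$, $A$, $B$, and $(c_{ab})$ as in Theorem~\ref{maint}, and put
\[
r=\lceil5(d+1)/\ep\rceil,\qquad \lambda=\lfloor t^{\ep/5}\rfloor,\qquad \beta=t^{1+\ep}/\alpha^2 .
\]
Implied constants may depend on $d,e,D,\ep$, and $t$ is always taken large enough. We suppose, for a contradiction, that the rank of $(c_{ab})$ is less than $t^{\ep^2/(30(d+1))}$. Since $r\le5.25(d+1)/\ep$, the $r$th power of this rank is at most $\lambda$.

As $f$ is nondegenerate, $f=g^\kappa f_0$, where $g\in\F[x,y]$ is irreducible and involves both $x$ and $y$, and where $g\nmid f_0$ and $k\nmid\kappa$. After renumbering the variables, $\partial g/\partial x_1\ne0$ and $\partial g/\partial y_1\ne0$. Write $\theta=y_1$ and $z=(y_2,\dots,y_e)$. Introduce $r$ blocks $y^{(1)},\dots,y^{(r)}$ of $e$ variables each, identify $y^{(r)}$ with $y$, let $y'$ denote the other blocks, and put
\[
G=\prod_{j<r}f(x,y^{(j)}),\qquad F=G\cdot f(x,y).
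\]
Let $\vartheta$ be a root of $g(x,\,\cdot\,,z)$ over $\F(x,z)$, and let $\Omega=\F(x,z)(\vartheta)$ be the function field of the hypersurface $g=0$. The derivations $\partial_i=\partial/\partial x_i$ extend to $\Omega$, and $\partial_1\vartheta\ne0$. For $2\le i\le d$, the derivation
\[
\xi_i=\partial_i-\frac{\partial_i\vartheta}{\partial_1\vartheta}\,\partial_1
\]
annihilates both $\vartheta$ and $z$.

\begin{lemma}\label{BS}
There is an integer $C\ge rD$, depending only on $d,e,D,r$, such that the following exist whenever $p>C$:
\begin{itemize}
\item a product $b(\sigma)$ of factors $w\sigma+u$, with integers $1\le u,w\le C$;
\item nonzero polynomials $\Delta_1\in\F[\theta,z,y']$ and $\Delta_2\in\F[y']$ of degree at most $C$;
\item a differential operator $P_1$ in $\xi_2,\dots,\xi_d$ with coefficients in $\Omega[\sigma,y']$, and a differential operator $P_2$ in $\partial_1,\dots,\partial_d$ with coefficients in $\F[x,\sigma,y']$, each having order at most $C$ and degree at most $C$ in $y'$;
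\end{itemize}
and for every integer $\sigma\ge0$ they satisfy
\begin{equation}\label{BSeq}
P_1(\sigma)G^{\sigma+1}=b(\sigma)\Delta_1(\vartheta,z,y')\,G^\sigma,\qquad
P_2(\sigma)G^{\sigma+1}=b(\sigma)\Delta_2(y')\,G^\sigma .
\end{equation}
\end{lemma}

\begin{proof}
We use the theorem of Bernstein~\cite{Be} and Kashiwara~\cite{Ka}. If $G$ is a nonzero regular function on an irreducible smooth affine variety over a field of characteristic zero, then there is a formal identity $P(\sigma)G^{\sigma+1}=b(\sigma)G^\sigma$, where $P(\sigma)$ is a differential operator on the variety depending polynomially on $\sigma$, and $b$ is a nonzero polynomial all of whose roots are negative rational numbers. (The identity is linear in $P$, so the general case follows from the complex one.)

If no $C$ works, take an ultraproduct of counterexamples with $C\to\infty$. This gives polynomials $f\neq0$ and $g$ over an algebraically closed field $\mathbb{K}$ of characteristic zero, with $g$ irreducible and involving both $x_1$ and $y_1$. Apply the theorem to $G$ on affine $d$-space over $\mathbb{K}(y')$. Apply it also on the variety $\{x\colon g=0,\ \partial g/\partial x_1\ne0\}$ over $\mathbb{K}(y,y')$. This variety is smooth and irreducible, and the $\xi_i$ form a basis of its vector fields. The function $G$ is nonzero on it, because $x_1,\dots,x_d$ are algebraically independent over $\mathbb{K}$ on the hypersurface $g=0$. Clearing denominators in $y$ and $y'$ and using a common $b$, we obtain~\eqref{BSeq} over $\mathbb{K}$, with $\sigma$ an indeterminate. After dividing by a formal power of $G$ and clearing powers of $\partial g/\partial x_1$, these are polynomial identities in finitely many coefficients, the first of them taken modulo $g$. They therefore hold in almost all of the counterexamples, a contradiction.
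\end{proof}

The remaining parameters are
\[
\mu=\Big\lceil\frac{5drDt}{\alpha}\Big\rceil,\qquad \ell=4C\mu,\qquad s=\Big\lceil\frac{3r^2e\lambda\ell}{\beta}\Big\rceil,\qquad \nu=rDs,\qquad N=t+s.
\]
The hypotheses on $\alpha$ give
\begin{equation}\label{sizes}
\alpha\le\mu\ll t^{1-\ep}\qquad\text{and}\qquad s\asymp\nu\asymp\alpha/\lambda^4 .
\end{equation}

\begin{lemma}\label{nonres}
For $0\le i\le\mu$, neither $b(N+i)$ nor $i-\kappa N$ is divisible by $p$.
\end{lemma}

\begin{proof}
Since $kt=p-1$, we have $k\big(w(N+i)+u\big)\equiv k\big(w(s+i)+u\big)-w$ and $k(i-\kappa N)\equiv\kappa+k(i-\kappa s)$ modulo $p$. The first right-hand side is a positive integer, and the second is a nonzero integer because $k\nmid\kappa$. By~\eqref{sizes}, both have absolute value at most $kt<p$.
\end{proof}

Put $\Delta=\Delta_1\Delta_2$, and fix $x_0\in\F^d$ such that $f(x_0,y)$ is not the zero polynomial. Let $\cB$ be the set of points of $B^r$ at which $F(x_0,\,\cdot\,)$ is nonzero, and at which $\Delta$ is nonzero after every permutation of the $r$ blocks. The points removed lie on a hypersurface of degree $O(1)$, so $\delta(\cB)\ge\beta/2$. Define the ring of Taylor expansions
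\[
\cR=\F[y^{(1)},\dots,y^{(r)}]\Big/\bigcap_{w\in\cB}\mathfrak{m}_w^s ,
\]
where $\mathfrak{m}_w$ is the maximal ideal of $w$. Both $\Delta$ and $F(x_0,\,\cdot\,)$ are units in $\cR$.

Regard $E=F^N$ as a polynomial in $x$, and let $W\subset\F[y',y]$ be the span of its coefficients. Then $\dim W\ll t^d$, and $W$ contains $E(a)$ for every $a\in\F^d$. The assumption on the rank enters only through the next lemma.

\begin{lemma}\label{HPlem}
There is a space $\Gamma$ of functions $A\to\F$, with $\dim\Gamma\le\lambda$, that has the following property. If $\eta\in\F^A$ is orthogonal to every product of an element of $\Gamma$ and a polynomial of degree at most $\nu$, then $\sum_{a\in A}\eta_aE(a)=0$ in $\cR$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be spanned by the functions $\gamma_w(a)=\prod_jc_{aw_j}$ with $w=(w_1,\dots,w_r)\in B^r$. Its dimension is at most the $r$th power of the rank. By the binomial theorem,
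\[
E(a)\equiv\gamma_w(a)\sum_{i<s}\binom Ni F(a,w)^{s-i}\big(F(a,\,\cdot\,)-F(a,w)\big)^i\pmod{\mathfrak{m}_w^s}.
\]
This remains true when $F(a,w)=0$, since $s-i\ge1$. The sum is a polynomial in $a$ of degree at most $rDs=\nu$.
\end{proof}

\begin{defn}
Let $h(M_1,\dots,M_r)$ be the dimension of the subspace of $\cR$ spanned by the products of elements of $W$ with polynomials that have degree at most $M_j$ in the block $y^{(j)}$ for each $j$.
\end{defn}

Multiplying one of the $M_j$ by $\lambda$ multiplies the number of available monomials by about $\lambda^e$. The central estimate says that $h$ falls short of this by a factor of $\lambda$.

\begin{prop}\label{growth}
If $M_1,\dots,M_{r-1}\ge\ell$ and $\ell\le m\le2r\ell$, then
\[
h(M_1-\ell,\dots,M_{r-1}-\ell,\lambda m)\ll\lambda^{e-1}h(M_1,\dots,M_{r-1},m).
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{maint}]
The function $h$ is symmetric, so Proposition~\ref{growth} applies to any block. Start with all arguments equal to $2r\ell$, and apply the proposition to each block in turn. When its turn comes, a block has degree at least $r\ell$, and at the end it has degree at least $\lambda r\ell-r\ell\ge\lambda\ell$. Therefore
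\[
h(\lambda\ell,\dots,\lambda\ell)\ll\lambda^{(e-1)r}h(2r\ell,\dots,2r\ell)\ll\lambda^{(e-1)r}\,t^d\,\ell^{er}.
\]
On the other hand, $r\lambda\ell<s\,\delta(\cB)/(re)$. By Lemma~\ref{wald}, the polynomials of degree at most $\lambda\ell$ in each block inject into $\cR$. Since $W$ contains the unit $E(x_0)$, we have $h(\lambda\ell,\dots,\lambda\ell)\gg(\lambda\ell)^{er}$. Hence $\lambda^r\ll t^d$, whereas $\lambda^r\gg t^{d+1}$ by the choice of $r$.
\end{proof}

The proof of Proposition~\ref{growth} has two parts. Section~\ref{secdim} shows that the growth is slow provided that certain linear functionals of low degree vanish, and Section~\ref{secvan} shows that they do.

\section{Dimension estimation}\label{secdim}

This section is linear algebra, in the spirit of the theorems of Macaulay and Green~\cite{Gr}. Let $\cP_m$ be the space of polynomials in $y=(\theta,z)$ of degree at most $m$, and let $L=\F(z)$. For a finite-dimensional $\F$-space $\cU$, a \emph{functional of degree at most $n$} is an $\F$-linear map $\Lambda\colon\cU\to L[\theta]$ whose values have degree at most $n$ in $\theta$. We extend it $\F[y]$-linearly to $\cU\otimes\F[y]$.

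\begin{prop}\label{propa}
Let $m\ge2$ and $\lambda\ge e$. Let $\cN$ and $\cU_0$ be subspaces of $\cU\otimes\cP_m$, and let $h$ be the codimension of $\cN$. Suppose that every functional of degree at most $\lambda m$ that vanishes on $\cN$ also vanishes on $\cU_0$. Then the image of $\cU_0\cP_{\lambda m}$ in
\[
\cQ=\big(\cU\otimes\cP_{(\lambda+1)m}\big)\big/\cN\cP_{\lambda m}
\]
has dimension $O_e(\lambda^{e-1}h)$.
\end{prop}

\begin{proof}
Put $m_1=(\lambda+1)m$. Let $\varrho$ be the dimension over $\F(y)$ of the quotient of $\cU\otimes\F(y)$ by the span of $\cN$, and let $\varrho_0$ be the dimension of the span of $\cU_0$ in this quotient. We will prove that
\begin{equation}\label{twoclaims}
\dim\cQ\le\varrho\dim\cP_{m_1}+O_e(\lambda^{e-1}h)\qquad\text{and}\qquad\varrho_0\ll_e\frac{h}{\lambda m^e}.
\end{equation}
These suffice. Indeed, the natural map from $\cQ$ to the quotient of $\cU\otimes\F(y)$ by the span of $\cN$ and $\cU_0$ kills $\cU_0\cP_{\lambda m}$, and its image has dimension at least $(\varrho-\varrho_0)\dim\cP_{m_1}$ over $\F$. Its kernel thus has dimension at most $\varrho_0\dim\cP_{m_1}+O_e(\lambda^{e-1}h)\ll_e\lambda^{e-1}h$.

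For the first estimate in~\eqref{twoclaims}, identify $\cP_m$ with the forms of degree $m$ in $Y_0,\dots,Y_e$. Choose these coordinates generically, so that the values of $\cN$ at $(1:0:\dots:0)$ span a subspace of codimension $\varrho$ in $\cU$. Fix a basis $(u_i)$ of $\cU$, and order the terms $u_iY^{\mathbf j}$ lexicographically in $\mathbf j$, breaking ties by $i$. Let $S_i$ be the set of $\mathbf j$ with $|\mathbf j|=m$ for which $u_iY^{\mathbf j}$ is not the leading term of an element of $\cN$. Then $\sum_i|S_i|=h$, and $(m,0,\dots,0)\in S_i$ for exactly $\varrho$ indices $i$.

The space $\cQ$ is spanned by the terms $u_iY^{\mathbf j}$ of degree $m_1$ such that every $\mathbf j'\le\mathbf j$ with $|\mathbf j'|=m$ lies in $S_i$. The $\varrho$ exceptional indices contribute at most $\varrho\dim\cP_{m_1}$ such terms. For any other $i$ we have $j_0<m$, and so $j_l\ge\lambda m/e\ge m$ for some $l\ge1$. Put $j_0'=\lfloor j_0/2\rfloor$ and $j_n'=\lfloor j_n/(2\lambda+2)\rfloor$ for $n\ne0,l$. These numbers sum to at most $m$, so we may choose $j_l'\in[0,m]$ with $|\mathbf j'|=m$. Then $\mathbf j'\in S_i$, and each pair $(\mathbf j',l)$ arises from at most $2(2\lambda+2)^{e-1}$ vectors $\mathbf j$. This proves the first estimate.

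For the second, let $\cK$ be the intersection of $\cU\otimes L[\theta]$ with the $\F(y)$-span of $\cN$. It defines a subbundle of the trivial bundle $\cU\otimes\cO$ on the projective line over $L$. By Grothendieck's splitting theorem, the subbundle and the quotient have the forms $\bigoplus_j\cO(-n_j)$ and $\bigoplus_{i\le\varrho}\cO(n'_i)$, with $n_j,n'_i\ge0$ and $\sum_j n_j=\sum_i n'_i$. We have $n_j\le m$, because the elements of $\cN$ span the subbundle generically.

Put $m_2=\lfloor m/2\rfloor$. Among the elements of $\cU\otimes L[\theta]$ of degree at most $m_2$, those in $\cK$ have codimension at least $\sum_j\min\{n_j,m_2+1\}\ge\frac12\sum_jn_j$. Choose this many terms $u_i\theta^j$ with $j\le m_2$ that are independent over $L$ modulo $\cK$. Their products with the monomials in $z$ of degree at most $m_2$ lie in $\cU\otimes\cP_m$ and are independent over $\F$ modulo $\cN$. Hence $\sum_in_i'\ll_eh/m^{e-1}$. Projection to the summand $\cO(n_i')$ is a functional of degree at most $n_i'$ that vanishes on $\cN$. By hypothesis it vanishes on $\cU_0$ if $n_i'\le\lambda m$. So $\varrho_0$ is at most the number of $i$ with $n_i'>\lambda m$, and the second estimate follows.
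\end{proof}

\section{Vanishing of the functionals}\label{secvan}

Fix $M_1,\dots,M_{r-1}$ and $m$ as in Proposition~\ref{growth}. We say that a polynomial $v$ has \emph{slack $j$} if its degree in $y^{(i)}$ is at most $M_i-j$ for every $i<r$. Let $\cU\subset\F[y',y]$ be the span of the products $vw$, where $v\in\F[y']$ has slack $0$ and $w\in W$. Let $\cN$ be the kernel of the multiplication map $\cU\otimes\cP_m\to\cR$, so that $\cN$ has codimension $h(M_1,\dots,M_{r-1},m)$. Finally, let $\cU_0\subset\cU\otimes\cP_m$ be the span of the elements $\Delta^\mu vw$, where $v\in\F[y']$ has slack $\ell$ and $w\in W$. Here $\Delta^\mu$ is expanded in monomials in $y$, which are placed in the factor $\cP_m$.

\begin{prop}\label{propb}
Every functional of degree at most $\lambda m$ that vanishes on $\cN$ also vanishes on~$\cU_0$.
\end{prop}

Propositions~\ref{propa} and~\ref{propb} together imply Proposition~\ref{growth}. Indeed, the multiplication map to $\cR$ factors through $\cQ$. Since $\Delta$ is a unit in $\cR$, the image of $\cU_0\cP_{\lambda m}$ there has dimension exactly $h(M_1-\ell,\dots,M_{r-1}-\ell,\lambda m)$.

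Fix a functional $\Lambda$ as in Proposition~\ref{propb}. Applying it to each coefficient of $E$, we obtain a polynomial $\Lambda(vE)\in L[x,\theta]$ for every $v\in\F[y']$ of slack $0$. Put
\[
\Phi(v)=f(x,y)^{-N}\Lambda(vE)\in\Omega(\theta),
\]
and extend $\Phi$ linearly to polynomials in $y'$ with coefficients in $\Omega(\theta)$. The derivations $\partial_i$ act on $\Omega(\theta)$ with $\partial_i\theta=0$. The first lemma says that $\Phi$ obeys the same differential equations as~$G^N$.

\begin{lemma}\label{solution}
Let $T=\sum_\gamma y'^\gamma T_\gamma$, where the $T_\gamma$ are differential operators in $\partial_1,\dots,\partial_d$ of order at most $C$ with coefficients in $\Omega$. If $TG^N=0$, then $\sum_\gamma T_\gamma\big(\Phi(y'^\gamma v)\big)=0$ for every $v\in\F[y,y']$ such that all the products $y'^\gamma v$ have slack $0$.
\end{lemma}

\begin{proof}
The $T_\gamma$ commute with multiplication by $y$, so we may take $v\in\F[y']$. The condition $TG^N=0$ is a linear system over $\F(x)$ in the coefficients of the $T_\gamma$, so we may assume that these lie in $\F[x]$. The operators $\widetilde T_\gamma=f^{N+C}T_\gamma f^{-N}$ then have coefficients in $\F[x,y]$, of degree at most $CD\le m$ in $y$. Moreover $\sum_\gamma\widetilde T_\gamma(y'^\gamma vE)=f^{N+C}v\,TG^N=0$. The coefficient of each monomial in $x$ in this identity is an element of $\cN$. Applying $\Lambda$ gives $\sum_\gamma\widetilde T_\gamma\big(\Lambda(y'^\gamma vE)\big)=0$, which is the claim.
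\end{proof}

Write $G=\sum_\gamma G_\gamma(x)y'^\gamma$. Taking $T=G\partial_i-N(\partial_iG)$ in Lemma~\ref{solution} yields
\begin{equation}\label{firstorder}
\sum_\gamma G_\gamma\,\partial_i\big(\Phi(y'^\gamma v)\big)=N\,\Phi\big((\partial_iG)v\big).
\end{equation}
We now use these equations to force a zero of high order along $g=0$.

\begin{lemma}\label{divis}
If $v\in\F[y']$ has slack $2C\mu$, then $R_v=\Lambda(\Delta_1^\mu vE)$ is divisible by $g^\mu$ in $L[x,\theta]$.
\end{lemma}

\begin{proof}
Let $\ord$ be the order of vanishing at $\theta=\vartheta$ on $\Omega(\theta)$. Then $\ord g=1$ and $\ord f=\kappa$. The derivations $\xi_i$ annihilate $\theta-\vartheta$, so they do not lower $\ord$. Put $\Phi_i(v)=\Phi(\Delta_1^iv)$, where $\Delta_1=\Delta_1(\theta,z,y')$. We show by induction on $i\le\mu$ that
\[
\ord\Phi_i(v)\ge i-\kappa N\qquad\text{for all $v\in\F[y']$ of slack $2Ci$.}
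\]
The case $i=\mu$ gives the lemma, by Gauss's lemma. The case $i=0$ holds because $\Lambda(vE)$ is a polynomial.

Assume the claim for some $i<\mu$, and put $n=i-\kappa N$. Let $v$ have slack $2Ci+C$. Apply~\eqref{firstorder} to $\Delta_1^iv$ with the derivation $\partial_1$, and compare the coefficients of $(\theta-\vartheta)^{n-1}$. On the right this coefficient is zero. On the left it is $-n\,\partial_1\vartheta$ times the coefficient of $(\theta-\vartheta)^n$ in $\Phi_i(Gv)$. Since $p\nmid n$ by Lemma~\ref{nonres}, we conclude that $\ord\Phi_i(Gv)\ge n+1$.

Now let $v$ have slack $2C(i+1)$, and write $P_1(N)=\sum_\gamma y'^\gamma P_{1,\gamma}$. By~\eqref{BSeq}, the operator $P_1(N)\circ G-b(N)\Delta_1(\vartheta,z,y')$ annihilates $G^N$. Lemma~\ref{solution} therefore gives
\[
b(N)\,\Phi_i\big(\Delta_1(\vartheta,z,y')v\big)=\sum_\gamma P_{1,\gamma}\big(\Phi_i(Gy'^\gamma v)\big).
\]
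The right-hand side has order at least $n+1$, and $b(N)\ne0$ in $\F$. Finally, $\theta-\vartheta$ divides $\Delta_1(\theta,z,y')-\Delta_1(\vartheta,z,y')$, so the induction hypothesis lets us replace $\vartheta$ by $\theta$ on the left. Thus $\ord\Phi_{i+1}(v)\ge n+1$.
\end{proof}

By Lemma~\ref{HPlem}, the values $R_v(a,\theta)$ for $a\in A$ are built from polynomials of degree only $\nu$ in $a$, and $\nu$ is much smaller than $\mu$. The next lemma shows that this is compatible with Lemma~\ref{divis} only if nearly all of these values vanish.

\begin{lemma}\label{disc}
Let $n$ be an integer with $n\ge\mu\ge8\lambda\nu$ and $\lambda n<p$. Let $R_1,\dots,R_\lambda\in L[x,\theta]$ have degree at most $\nu$ in $x$ and at most $n$ in $\theta$. Let $S\subset\F^d$ be a finite set such that, for each $a\in S$, some nonzero $L$-linear combination $R$ of the polynomials $R_i(a,\theta)$ is divisible by $g(a,\theta,z)^\mu$. Then $\delta(S)\ll\lambda^2\nu n/\mu$.
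\end{lemma}

\begin{proof}
We may assume that $R_1,\dots,R_l$ form a basis for the $L(x)$-span of the $R_i$, and that $l\ge1$. By Cramer's rule, for all $a$ outside a hypersurface of degree at most $\lambda\nu$, the polynomials $R_1(a,\theta),\dots,R_l(a,\theta)$ span the others. The Wronskian $\cW=\det(\partial_\theta^{j-1}R_i)_{i,j\le l}$ has degree at most $\lambda\nu$ in $x$ and at most $\lambda n$ in $\theta$. It is nonzero because $n<p$: in a basis with distinct degrees in $\theta$, its leading coefficient is a nonzero multiple of the Vandermonde determinant of those degrees.

Discard the points of $S$ on the hypersurface above, those with $\cW(a,\theta)=0$, and those at which the leading coefficient of $g$ in $\theta$ vanishes. For each remaining point $a$, choose a root $\theta_a\in\overline L$ of $g(a,\theta,z)$. Up to a nonzero constant, $\cW(a,\theta)$ is the Wronskian of a basis containing $R$. It therefore vanishes at $\theta_a$ to order at least $\mu-\lambda\ge3\mu/4$.

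Factor $\cW=q_1(\theta)q_2(x)\prod_i\cW_i^{e_i}$, where the $\cW_i\in\overline L[x,\theta]$ are irreducible and involve both $x$ and $\theta$. The polynomial $q_1$ has at most $4\lambda n/\mu$ roots $\theta_0$ of multiplicity at least $\mu/4$. For each of them, $g(x,\theta_0,z)$ is a nonzero polynomial in $x$, since $g$ is irreducible in $L[x,\theta]$ and involves $x$. Discard its zeros as well. All the discarded points lie on a hypersurface of degree at most $2\lambda\nu+D+4D\lambda n/\mu\ll\lambda^2\nu n/\mu$.

For a point $a$ that is left, let $\mu_i$ be the multiplicity of $\theta_a$ in $\cW_i(a,\theta)$. Then $\sum_ie_i\mu_i\ge\mu/2$, while $\sum_ie_i\le\lambda\nu\le\mu/8$. The Sylvester matrix of $\cW_i$ and $\partial_\theta\cW_i$ has corank at least $\mu_i-1$ at $x=a$, so its determinant vanishes there to order at least $\mu_i-1$. Hence the polynomial
\[
\prod_i\operatorname{Res}_\theta(\cW_i,\partial_\theta\cW_i)^{e_i}
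\]
vanishes to order at least $\mu/4$ at every point that is left. It is nonzero because $\lambda n<p$, and its degree in $x$ is at most $2\lambda^2\nu n$. Lemma~\ref{wald} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propb}]
Let $v\in\F[y']$ have slack $2C\mu$. The degree of $R_v$ in $\theta$ is at most $n=2\lambda m$. If $\eta$ is as in Lemma~\ref{HPlem}, then $\sum_a\eta_a\Delta_1^\mu vE(a)\in\cN$, and so $\sum_a\eta_aR_v(a,\theta)=0$. By duality, there are $\gamma_1,\dots,\gamma_\lambda\in\Gamma$ and polynomials $R_i\in L[x,\theta]$, of degree at most $\nu$ in $x$ and at most $n$ in $\theta$, such that
\[
R_v(a,\theta)=\sum_{i\le\lambda}\gamma_i(a)R_i(a,\theta)\qquad\text{for all }a\in A.
\]
By~\eqref{sizes}, we have $n\ge\mu\ge8\lambda\nu$ and $\lambda n\ll\lambda^2t^{1-\ep}=o(t)$. Lemmas~\ref{divis} and~\ref{disc} show that the set $S_v=\{a\in A\colon R_v(a,\theta)\ne0\}$ satisfies $\delta(S_v)\ll\lambda^3\nu\ll\alpha/\lambda$. Since $\F$ is infinite, a generic $v$ has $S_v$ equal to the union of all these sets. Remove this union from $A$, together with the points $a$ for which $f(a,y)$ is the zero polynomial. What remains is a set $A_1$ with $\delta(A_1)\ge\alpha/2$.

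Put $\Psi(v)=\Phi(\Delta_1^\mu v)$. We have shown that, for every $v\in\F[x,y']$ of slack $2C\mu$, the function $\Psi(v)$ is regular and equal to zero at each point $x=a$ of $A_1$. Equation~\eqref{firstorder} and the Leibniz rule give
\[
\partial_i\big(\Psi(G^jv)\big)=\Psi\Big(G^{j-1}\big((N+j)(\partial_iG)v+G\,\partial_iv\big)\Big)\qquad(j\ge1).
\]
So if $v\in\F[y']$ has slack $3C\mu$, then all derivatives of $\Psi(G^\mu v)$ of order at most $\mu$ vanish on $A_1$. As $\mu<p$, the polynomial $f^N\Psi(G^\mu v)$ vanishes to order at least $\mu$ at every point of $A_1$. Its degree in $x$ is at most $rD(N+\mu)\le2rDt<\mu\,\delta(A_1)/d$. By Lemma~\ref{wald},
\begin{equation}\label{top}
\Psi(G^\mu v)=0\qquad\text{for all $v\in\F[y']$ of slack $3C\mu$.}
\end{equation}

It remains to remove the factor $G^\mu$. For $0\le i<\mu$, write $P_2(N+i)=\sum_\gamma y'^\gamma P_{2,\gamma}$. By~\eqref{BSeq}, the operator $P_2(N+i)\circ G^{i+1}-b(N+i)\Delta_2G^i$ annihilates $G^N$, so Lemma~\ref{solution} gives
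\[
b(N+i)\,\Psi(\Delta_2G^iv)=\sum_\gamma P_{2,\gamma}\big(\Psi(G^{i+1}y'^\gamma v)\big).
\]
Here $b(N+i)\ne0$ in $\F$ by Lemma~\ref{nonres}. Starting from~\eqref{top}, induction on $j\le\mu$ shows that $\Psi(\Delta_2^jG^{\mu-j}v)=0$ for all $v\in\F[y']$ of slack $3C\mu+Cj$. For $j=\mu$ this says that $\Lambda(\Delta^\mu vE)$ is the zero polynomial in $x$ whenever $v$ has slack $\ell$. Since $W$ is spanned by the coefficients of $E$, the functional $\Lambda$ vanishes on $\cU_0$.
\end{proof}

\end{document}
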